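\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{pro}{Proposition}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{theo}[pro]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}_\mu}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\op}{\mathrm{op}}

\title{Higher order Cheeger inequalities on convex domains,\\ uniformly in the order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

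\begin{abstract}
We prove that on a convex domain of $\R^n$, and more generally for a log-concave
measure, the $k$-th Neumann eigenvalue and the square of the $k$-th Cheeger constant
agree up to a factor $C\log(1+\min\{k,n\})$. This factor has the optimal order for every
$k$ and $n$. Thus isoperimetry determines the whole spectrum, with a loss that is
independent of the index and only logarithmic in the dimension. On closed manifolds of
nonnegative Ricci curvature we obtain the factor $C\sqrt n$. The proof builds disjoint
test functions from the heat kernel. Its main step is a dichotomy: either the stochastic
flow of the diffusion contracts all but a few directions, or the directions that it
does not contract can be located and used to cut the space by linear functions. We also
deduce two-sided isoperimetric bounds for a range of Steklov eigenvalues of convex domains.
\end{abstract}

\section{Introduction}

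Let $\Omega\subset\R^n$ be a bounded convex domain with outward unit normal $\nu$. We
denote the eigenvalues of the Neumann problem
\[
\begin{cases}\Delta f+\lambda f=0&\text{in }\Omega\\
\partial_\nu f=0&\text{on }\partial\Omega\end{cases}
\]
by $0=\lambda_1<\lambda_2\le\cdots\le\lambda_k\le\cdots\nearrow\infty$. By Cheeger's
inequality \cite{Ch} and its converse, due to Buser \cite{Bu} and Ledoux \cite{Le}, the
eigenvalue $\lambda_2$ is the square of an isoperimetric constant $h_2$, up to universal
factors. This equivalence is basic in high dimensional convex geometry, see
\cite{Mil,BKL}. Our purpose is to find its optimal form for the rest of the spectrum.

Here is what was known. The higher order Cheeger constants $h_k$, defined below, measure
the cost of isolating $k$ disjoint sets. Lee, Oveis Gharan and Trevisan \cite{LOT} proved
Miclo's conjecture \cite{Mi1} that $h_k^2/\lambda_k$ is bounded on graphs by a function
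of $k$. Their result was carried to manifolds by Miclo \cite{Mi2} and Funano \cite{Fu},
and to the Steklov problem by Hassannezhad and Miclo \cite{HM}, who raised the question
of the right dependence on $k$. On graphs the optimal bound $C\log k$ was recently
obtained by Li \cite{Li}, following \cite{LOT,LRTV}. In nonnegative curvature, Funano
\cite{Fu} and Liu \cite{Liu} compared $\lambda_k$ and $h_k^2$ in both directions, up to
powers of $k$. All these estimates degenerate as $k\to\infty$. On convex domains, the
classical packing argument based on \cite{Cheng,PW} does give a bound independent of
$k$, but of order $n^2$. For $k=2^n$, say, the best of these bounds is of order $n$.

We work with a probability measure $\mu$ in one of two settings.
\begin{itemize}
\item[(\textsf{LC})] Log-concave measures: $\mu=e^{-V}dx$ on $\R^n$, where
$V:\R^n\to\R\cup\{+\infty\}$ is convex. The uniform measure on $\Omega$ is an example.
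\item[(\textsf{RM})] Riemannian manifolds: $\mu=e^{-V}d\mathrm{vol}$ on a closed connected
manifold of dimension $n$, where $V$ is smooth and $\mathrm{Ric}+\nabla^2V\ge0$.
\end{itemize}
Write $\|f\|$ for the norm of $L^2(\mu)$, and put $\cE(f):=\int|\nabla f|^2d\mu$ and
$\cR(f):=\cE(f)/\|f\|^2$. Test functions are Lipschitz with compact support. By
truncation one may equally use locally Lipschitz functions of finite norm and energy.
Functions are called \emph{disjoint} if their pairwise products vanish. Define
\[
\lambda_k:=\inf_{\dim E=k}\ \sup_{f\in E\setminus\{0\}}\cR(f),\qquad
\Lambda_k:=\inf_{\phi_1,\dots,\phi_k}\max_j\cR(\phi_j),\qquad
h_k:=\inf_{A_1,\dots,A_k}\max_j\frac{\mu^+(A_j)}{\mu(A_j)} .
\]
Here the $\phi_j$ are disjoint and nonzero, the $A_j$ are disjoint Borel sets of
positive measure, and $\mu^+$ is the lower outer Minkowski content. For the uniform
measure on $\Omega$, the $\lambda_k$ are the Neumann eigenvalues. The sequence
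$(\Lambda_k)$ is the \emph{Dirichlet connectivity spectrum} of \cite{Mi1,Mi2}. The
definitions and the co-area inequality give
\begin{equation}\label{easy}
\lambda_k\le\Lambda_k,\qquad h_k^2\le4\Lambda_k .
\end{equation}
Throughout, $c$ and $C$ denote positive universal constants. Our main result is the
following.

\begin{theorem}\label{A}
In setting \textup{(\textsf{LC})}, for every $k\in\mathbb N$ we have
$\Lambda_k\le C\log(1+\min\{k,n\})\,\lambda_k$ and $\Lambda_k\le Ch_k^2$. Consequently
\[
\frac{c}{\log(1+\min\{k,n\})}\,h_k^2\ \le\ \lambda_k\ \le\ C\,h_k^2 .
\]
\end{theorem}

For every pair $k\ge2$, $n\ge1$, the logarithm is needed already for a box, see
Example~\ref{ex}. The substance of the theorem is the bound by $\log(1+n)$. The bound by
$\log(1+k)$ is the counterpart of the results for graphs, and the upper bound on
$\lambda_k$ is an adaptation of Ledoux's argument. The part of the proof that does not
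use the linear structure of $\R^n$ yields

\begin{theorem}\label{B}
In setting \textup{(\textsf{RM})}, for every $k\in\mathbb N$ we have
$\Lambda_k\le C\sqrt n\,\lambda_k$. In particular $h_k\le Cn^{1/4}\sqrt{\lambda_k}$.
\end{theorem}

Theorem \ref{A} also applies to the Steklov eigenvalues $0=\sigma_1<\sigma_2\le\cdots$
of $\Omega$. Let $\kappa_k$ be the Dirichlet--Steklov connectivity spectrum of \cite{HM},
defined like $\Lambda_k$ with the quotient
$\int_\Omega|\nabla f|^2/\int_{\partial\Omega}f^2$.

\begin{prop}\label{C}
Let $\Omega\subset B(0,R)$ be a convex domain with $0<r\le x\cdot\nu\le r'$ a.e.\ on
$\partial\Omega$. For every $k$ such that $h_k\le cn/R$,
\[
\frac{c\,r\,h_k^2}{n\log(1+\min\{k,n\})}\ \le\ \sigma_k\ \le\ \kappa_k\ \le\
\frac{C\,r'h_k^2}{n}.
\]
\end{prop}

One can take $r=r'$ whenever $\Omega$ is circumscribed about a ball. For the ball and
the cube, the range of Proposition \ref{C} contains all $k\le e^{cn}$, as one sees by
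testing with products of coordinates.

\begin{rem}
We do not know whether $\kappa_k\le C\log(1+n)\sigma_k$ holds for all convex domains
and all $k$, nor whether the factor $\sqrt n$ in Theorem \ref{B} is optimal.
\end{rem}

Let us outline the proofs, with the normalization $\lambda_k\approx1$. We obtain
disjoint functions by writing a probability density as a mixture of pieces that have
small Fisher information and that each occupy a fraction about $1/k$ of it. Pieces that
are too large by a factor $e^{\delta}$ can be cut down by the spectral embedding, at a
cost of order $\delta$. Used alone, this is the method of \cite{LOT,LRTV}, and it gives
$\log k$. We show that the heat kernel at time $T$ provides pieces that are too large by
only $e^{CT}$, whatever $k$ is, at a cost $n/T$. Balancing the two costs proves Theorem
\ref{B}; a heat kernel count of eigenvalues in the same spirit appears for graphs in
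\cite{ABS}. In $\R^n$ the cost of the heat kernel is in fact $p/T$, where $p$ counts the
directions not contracted by the stochastic flow. If $p$ is much larger than $T$, we
locate these directions and cut along them, which finishes the proof at once. If not, we
may halve $T$. This descent takes us from $T\approx n$ to $T\approx\log n$.

Section \ref{S2} contains the arguments common to both settings and the proof of Theorem
\ref{B}. In Section \ref{S3} we prove Theorem \ref{A} and Proposition \ref{C}, and give
the example. Appendix \ref{App} removes a smoothness assumption and proves the bound
$\Lambda_k\le Ch_k^2$.

\section{The nonnegative curvature framework}\label{S2}

Call a log-concave measure \emph{regular} if $V$ is finite and smooth and each of its
derivatives of order at least two is bounded. In this section $\mu$ is either regular or
as in (\textsf{RM}). Let $L:=\Delta-\nabla V\cdot\nabla$. Denote by $P_t$ its semigroup,
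by $p_t(x,y)$ the heat kernel with respect to $\mu$, and by $X_t^x$ the diffusion started
at $x$. We use four standard facts.
\begin{itemize}
\item[(P1)] $X^x_t$ and $X^y_t$ can be coupled so that $d(X^x_t,X^y_t)\le d(x,y)$
\cite{vRS}.
\item[(P2)] $(P_tf(x))^2\le P_t(f^2)(y)\,e^{d(x,y)^2/2t}$ \cite{W}.
\item[(P3)] $\EE\exp\big(d(X^x_t,G)^2/8t\big)\le1/\PP[X^x_t\in G]$ for every Borel set $G$.
\item[(P4)] $|\nabla P_tf|^2\le P_t(f^2)/2t$ \cite{BGL}.
\end{itemize}
For (P3), recall that the law of $X_t^x$ satisfies the logarithmic Sobolev inequality,
hence the transport inequality $W_2^2\le4t\,\mathrm{Ent}$, of a Gaussian measure of
variance $2t$ \cite{BGL}. Apply the latter to an arbitrary measure and to the law
conditioned on $G$, then use the triangle inequality and the Gibbs variational principle.

Fix $k\ge2$, and set $\eta:=1/100$ and $N:=\eta k$. A \emph{decomposition} of a probability
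density $g$ is a pair of random variables $(X,\omega)$ such that $X$ has law $g\mu$ and,
given the \emph{label} $\omega$, has law $\rho_\omega\mu$ with $\sqrt{\rho_\omega}$ locally
Lipschitz. Its \emph{score}, \emph{energy} and \emph{ratio} are
\[
S:=\nabla\log\rho_\omega(X),\qquad \EE|S|^2=4\,\EE\,\cE(\sqrt{\rho_\omega}),\qquad
\imath:=\frac{\rho_\omega(X)}{g(X)} .
\]
A \emph{refinement} is a decomposition $(X,\omega')$ in which $\omega'$ determines
$\omega$. We say that
\begin{itemize}
\item a decomposition has \emph{defect at most} $\delta$, where $\delta\ge\log(1/\eta)$,
if $\PP[\imath<Ne^{-\delta}]\le2\eta$;
\item a number $J>0$ is \emph{sufficient} if some decomposition of some density has
energy at most $J$ and satisfies $\PP[\imath>N]>\eta$.
\end{itemize}
The second definition is justified by

\begin{pro}\label{round}
If $J$ is sufficient, then $\Lambda_{2k}\le C(J+\lambda_2)$.
\end{pro}

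By scaling, it is enough to find a sufficient $J$ under the assumption
\begin{equation}\label{norm}
\lambda_k<1,
\end{equation}
which is in force until the end of the section. Choose orthonormal functions
$f_1=1,f_2,\dots,f_k$ in the spectral subspace of $-L$ for $[0,1]$. They are smooth. Put
\[
F:=(f_1,\dots,f_k),\qquad u:=|F|^2\ge1,\qquad \bar u(x):=\sup_y\,u(y)e^{-3d(x,y)} .
\]
Write $I(g):=4\cE(\sqrt g)$ for the Fisher information of a density. With
$\hat F:=F/\sqrt u$ we have $|\nabla F|^2=|\nabla\sqrt u|^2+u|\nabla\hat F|^2$. Therefore
\begin{equation}\label{emb}
I(u/k)\le4,\qquad\int|\nabla\hat F|^2\,\frac uk\,d\mu\le1 .
\end{equation}

\begin{pro}\label{spec}
If $u/k$ has a decomposition of energy at most $J_0$ and defect at most $\delta$, then
$J_0+24\delta$ is sufficient.
\end{pro}

Decompositions of small defect come from the heat kernel. In the \emph{heat
decomposition} of $g$ at time $t$, the label $Y$ has law $p_t(X,\cdot)\mu$ given $X$, so
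that $\rho_y=g\,p_t(\cdot,y)/P_tg(y)$. Let
\[
\cI_t(x):=\int\frac{|\nabla_xp_t(x,y)|^2}{p_t(x,y)}\,\mu(dy).
\]

\begin{pro}\label{heat}
The function $\bar u$ is finite and $\log\bar u$ is $3$-Lipschitz. Let $g$ be a probability
density such that $\sqrt g$ is locally Lipschitz and $g\le K\bar u/k$ for some $K>0$. Then
its heat decomposition at time $t$ has energy $I(g)+\int\cI_t\,g\,d\mu$ and satisfies
\[
\PP\big[\imath<Ne^{-10t-16}/K\big]\le2\eta .
\]
\end{pro}

Below we use the following fact. If $a_1,\dots,a_m\ge0$ are locally Lipschitz, then the
functions $\hat a_j:=(a_j-\max_{l\ne j}a_l)_+$ are disjoint, and
\begin{equation}\label{hat}
\sum_j|\nabla\hat a_j|^2\le2\sum_j|\nabla a_j|^2\quad\text{a.e.}
\end{equation}

\begin{proof}[Proof of Proposition \ref{round}]
\emph{Step 1: a fraction of the $k$ functions.} Take a decomposition as in the
definition, with independent labels $\omega_1,\dots,\omega_m$, where $m:=\lceil N/8\rceil$.
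Put $a_j:=\sqrt{\rho_{\omega_j}}$. Since $\EE\rho_\omega=g$, Markov's inequality shows that
for a.e.\ $x$ with $g(x)>0$ we have $\max_{l\ge2}a_l(x)^2\le Ng(x)/4$ with probability at
least $1/2$. If moreover $a_1(x)^2>Ng(x)$, then $\hat a_1(x)\ge a_1(x)/2$. Hence
$\EE\|\hat a_1\|^2\ge\eta/8$, and by \eqref{hat},
\[
\EE\sum_j\Big(\|\hat a_j\|^2-\frac{\eta}{8J}\,\cE(\hat a_j)\Big)
\ge m\Big(\frac\eta8-\frac\eta{16}\Big)\ge\frac{\eta^2k}{128}.
\]
Each term of the sum is at most $1$, and is positive only if $\cR(\hat a_j)<8J/\eta$. So
$\Lambda_{k'}\le8J/\eta$ for $k':=\lceil\eta^2k/128\rceil$.

\emph{Step 2: $\Lambda_{2j-1}\le C\Lambda_j$ for all $j$.} Let $\phi_1,\phi_2$ be disjoint
test functions of norm $1$ and energy at most $\Lambda$. We apply Klartag's needle
decomposition \cite[Theorems 1.4 and 1.5]{Kl} to $\phi_1^2-\phi_2^2$. It provides a
$1$-Lipschitz function $\xi$ and a disintegration of $\mu$, on a set outside which
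$\phi_1^2-\phi_2^2$ vanishes a.e., into measures $\mu_\alpha$ carried by geodesics. Each
geodesic is parametrized by $\xi$ at unit speed, $\mu_\alpha$ has a log-concave density
$\varrho$ in this parameter, and $\int\phi_1^2d\mu_\alpha=\int\phi_2^2d\mu_\alpha$. (If
$n=1$, there is a single needle.)

On each needle one of the two functions, say $\phi_i$, vanishes at the mode of $\varrho$,
which may be an endpoint. Integrating from the mode, away from which $\varrho$ decreases,
we get
\[
\phi_i^2\varrho\le2\int|\phi_i||\nabla\phi_i|\,d\mu_\alpha .
\]
For one value of $i$, the needles on which this bound holds carry at least half of
$\phi_i^2\mu$. Thus $\phi_i^2\mu$ dominates a measure of mass $1/2$ whose image under
$\xi$ has density at most $2\sqrt\Lambda$. It follows that there are numbers $s<s'$ with
$s'-s\ge1/(12\sqrt\Lambda)$ such that $\{\xi\le s\}$ and $\{\xi\ge s'\}$ both have mass at
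least $1/6$ for $\phi_i^2\mu$. Multiply $\phi_i$ by two disjoint
$24\sqrt\Lambda$-Lipschitz cutoffs, equal to $1$ on these respective sets. This splits
$\phi_i$ into two disjoint functions with $\cR\le6\cdot25^2\Lambda$. Consequently, among
$j$ disjoint test functions, all but at most one can be split in this way.

\emph{Step 3: $\Lambda_2\le8\lambda_2$.} Let $\lambda>\lambda_2$ and take a function of
mean zero with $\cR<\lambda$. Subtract a median and take the positive or the negative
part. We obtain $f\ge0$ with $\|f\|=1$, $\cE(f)<\lambda$ and $\mu[f=0]\ge1/2$. The
functions $(f-\frac12)_+$ and $(\frac12-f)_+$ are disjoint and have $\cR\le8\lambda$.

To conclude, start from $\Lambda_{\max\{k',2\}}$ and apply Step 2 a bounded number of
times.
\end{proof}

The next lemma says that a noisy observation which does not reveal much information must
concern a quantity that is already almost known. It is a version in probability of the
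relation between information and estimation error in \cite{GSV}. Gaussian observations
are also the basis of Eldan's stochastic localization \cite{El}.

\begin{lem}\label{obs}
Suppose that $J$ is not sufficient. Let $(X,\omega)$ have energy at most $J_1$ and be a
refinement of a decomposition of defect at most $\delta$. Let $\Phi(\cdot,\omega)$ be a
locally Lipschitz map from $\{\rho_\omega>0\}$ to a Euclidean space, with
$\sqrt{\rho_\omega}\,|\nabla\Phi|$ locally bounded, and assume that
\[
J_2:=J_1+\EE|\nabla\Phi(X,\omega)|^2\le J .
\]
Then $(X,\omega)$ has a refinement of energy at most $J_2$, whose label contains a point
$X'\in\{\rho_\omega>0\}$ such that
\[
\PP\big[\,|\Phi(X,\omega)-\Phi(X',\omega)|^2\ge24\delta\,\big]\le10\eta .
\]
\end{lem}

\begin{proof}
We omit $\omega$ from $\Phi$. Let $Y:=\Phi(X)+Z$, where $Z$ is an independent standard
Gaussian vector. The score of $(X,(\omega,Y))$ is $S+(\nabla\Phi)^{\mathsf T}Z$, so its
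energy is at most $J_2$. Let $X'$ be a conditionally independent copy of $X$ given
$(\omega,Y)$. Adding $X'$ to the label does not change the conditional law of $X$.

Let $\imath_0,\imath_1,\imath_2$ be the ratios of the decomposition of defect at most
$\delta$, of $(X,\omega)$ and of $(X,(\omega,Y))$. Since $\EE[\imath_0/\imath_1]\le1$, we
have $\PP[\imath_1<Ne^{-2\delta}]\le3\eta$. Since $J$ is not sufficient,
$\PP[\imath_2>N]\le\eta$. So the quotient $\rho_{\omega,Y}/\rho_\omega$, evaluated at $X$,
or equally at $X'$, exceeds $e^{2\delta}$ with probability at most $4\eta$.

Put $D:=\Phi(X')-\Phi(X)$ and consider the event
\[
E:=\big\{|D|^2\ge24\delta,\ \langle Y-\Phi(X),D\rangle\ge|D|^2/2\big\}.
\]
If $X'$ were instead drawn from $\rho_\omega\mu$, conditionally independently of $(X,Y)$
given $\omega$, then $D$ would be independent of $Z$ and $E$ would have probability at most
$e^{-3\delta}$. The true law has density $\rho_{\omega,Y}(X')/\rho_\omega(X')$ with respect
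to that one. Hence $\PP[E]\le4\eta+e^{-\delta}\le5\eta$. Finally
\[
\langle Y-\Phi(X),D\rangle+\langle Y-\Phi(X'),-D\rangle=|D|^2 ,
\]
so by the symmetry between $X$ and $X'$ we have $\PP[|D|^2\ge24\delta]\le2\PP[E]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spec}]
Suppose not. By \eqref{emb}, Lemma \ref{obs} applies to $\Phi=\sqrt{24\delta}\,\hat F$. We
get a refinement whose label contains a unit vector $v$ such that
$\langle\hat F(X),v\rangle>1/2$ with probability at least $1-10\eta$. On the other hand,
its ratio satisfies $\PP[\imath>N]\le\eta$, and by orthonormality
\[
\PP\big[\langle\hat F(X),v\rangle>\tfrac12,\ \imath\le N\big]
\le4N\,\EE\int\langle\hat F,v\rangle^2\,\frac uk\,d\mu=4\eta .
\]
Thus $1-10\eta\le5\eta$, which is false.
\end{proof}

\begin{proof}[Proof of Proposition \ref{heat}]
Fix $x$, and let $\gamma>0$ be such that $\PP[p_t(x,X^x_t)<\gamma]>\eta$. Let $\|h\|=1$ and
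$s\ge4t$, and put $G:=\{P_s(h^2)\le2\gamma/\eta\}$. Then $\mu(G^c)\le\eta/2\gamma$, and so
$\PP[X^x_t\in G]\ge\eta/2$. By (P2),
\[
|P_sh(z)|\le\sqrt{2\gamma/\eta}\;e^{d(z,G)^2/4s}\quad\text{for all }z .
\]
Take $z=X_t^y$ and average. By (P1) and then (P3),
\[
|P_{t+s}h(y)|\le\sqrt{2\gamma/\eta}\;e^{d(x,y)^2/2s}\,\EE e^{d(X^x_t,G)^2/2s}
\le\sqrt{8\gamma/\eta^3}\;e^{d(x,y)^2/2s}.
\]
Every unit vector in the span of the $f_j$ is the image under $P_{t+s}$ of a function of
norm at most $e^{t+s}$. Choosing $s=4t+d(x,y)$, we obtain
\[
u(y)\le8\gamma\eta^{-3}e^{2t+2s+d(x,y)^2/s}\le8\gamma\eta^{-3}e^{10t+3d(x,y)} .
\]
Hence $\bar u(x)\le8\gamma\eta^{-3}e^{10t}$. So $\bar u$ is finite, $\log\bar u$ is
$3$-Lipschitz by its definition, and
\begin{equation}\label{low}
\PP\big[p_t(x,X^x_t)<\tfrac18\eta^3e^{-10t}\bar u(x)\big]\le\eta .
\end{equation}

The ratio of the heat decomposition is $p_t(X,Y)/P_tg(Y)$. By reversibility
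$\EE[P_tg(Y)/g(X)]\le1$, so $P_tg(Y)\le g(X)/\eta$ with probability at least $1-\eta$.
Together with \eqref{low}, this gives $\imath\ge N\eta^3e^{-10t}/8K$ with probability at
least $1-2\eta$, and $\eta^3/8>e^{-16}$. The score is
$\nabla\log g(X)+\nabla_x\log p_t(X,Y)$. Its second term has mean zero given $X$, which
proves the formula for the energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The case $k=1$ is trivial. Otherwise assume \eqref{norm}. Apply (P4) to
$f=\partial_v\log p_t(x,\cdot)$, with $v$ running over an orthonormal basis at $x$. This
gives $\cI_t\le n/2t$. By Proposition \ref{heat} and \eqref{emb}, the heat decomposition of
$u/k$ at time $\sqrt n$ has energy at most $4+\sqrt n/2$ and defect at most
$10\sqrt n+16$. Propositions \ref{spec} and \ref{round} yield $\Lambda_k\le C\sqrt n$.
\end{proof}

\section{The Euclidean framework}\label{S3}

We now let $\mu$ be a regular log-concave measure on $\R^n$, and keep the notation of
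Section \ref{S2}. Put $H:=\nabla^2V\succeq0$, $\ell:=\log(en)$ and $\beta:=10^7$. Most of
this section is devoted to the following result.

\begin{theo}\label{main}
Under \eqref{norm}, the number $6\beta\ell$ is sufficient.
\end{theo}

For matrices, $|\cdot|$ and $\langle\cdot,\cdot\rangle$ refer to the Hilbert--Schmidt
structure. For a field $B$ of symmetric matrices define
\[
\cD(B):=|\nabla B|^2+\Tr(HB^2),\qquad
(\dv B)_j:=\sum_i\big(\partial_iB_{ij}-B_{ij}\,\partial_iV\big).
\]
A field of large rank for which $\cD$ is small describes many directions that turn slowly
and along which $V$ is nearly affine. The first lemma shows that such a field removes the
defect of a decomposition.

\begin{lem}\label{flat}
Let $\psi\ge0$ be bounded and Lipschitz with $\|\psi\|=1$. Let $B$ be a field of symmetric
matrices on $\{\psi>0\}$ such that $\psi B$, extended by zero, is Lipschitz, and
\[
|B|=1,\qquad\|B\|_\op^2\le1/p,\qquad\int\cD(B)\,\psi^2d\mu\le\varepsilon .
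\]
Suppose that a heat decomposition of $\psi^2$ has energy at most $J_0$ and defect at most
$\delta$, and that $p\ge10^5\delta$. Then $3\max\{J_0,10^3\delta\varepsilon\}$ is sufficient.
\end{lem}

The fields to which we apply it come from the stochastic flow. Write
$dX_t=-\nabla V(X_t)\,dt+\sqrt2\,db_t$, where $b$ is a Brownian motion. The derivative $Q_t$ of
the map $x\mapsto X^x_t$ solves $\dot Q_t=-H(X_t^x)Q_t$ with $Q_0=\Id$, so $|Q_tv|$ is
nonincreasing for every $v$. The field $M_t(x):=\EE[Q_t^{\mathsf T}Q_t]$ satisfies
\begin{equation}\label{M}
0\preceq M_t\preceq\Id,\qquad\partial_tM=LM-HM-MH,\qquad M_0=\Id .
\end{equation}
As $\mu$ is regular, the spatial derivatives of $M_t$ are bounded, locally uniformly in
$t$. The Bismut--Elworthy--Li formula \cite{EL} reads
\[
\partial_v\log p_{2t}(x,y)=\frac1{\sqrt2\,t}\,
\EE\Big[\int_t^{2t}\langle Q_sv,db_s\rangle\ \Big|\ X^x_{2t}=y\Big].
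\]
By Jensen's inequality and the It\^o isometry, it implies
\begin{equation}\label{bis}
\cI_{2t}\le\frac{\Tr M_t}{2t}.
\end{equation}

Let $w:=\min\{\bar u,R\}$, where the constant $R$ is so large that
$W:=\int w\,d\mu\ge k/2$. The function $w$ is bounded and positive, and
$|\nabla\log w|\le3$ a.e.

\begin{lem}\label{contr}
Suppose that \eqref{norm} holds and that $6\beta\ell$ is not sufficient. Then for every
$T=q\ell$ with $q\in\{1,2,4,8,\dots\}$,
\begin{equation}\label{claim}
\int_{\{\Tr M_T>\beta T+1\}}w\,d\mu\le We^{-21T}.
\end{equation}
\end{lem}

\begin{proof}[Proof of Lemma \ref{flat}]
We first show that
\begin{equation}\label{div}
\|\psi\dv B\|\le\sqrt\varepsilon+4\sqrt{J_0/p}.
\end{equation}
Bochner's formula for a bounded Lipschitz vector field $\xi$ is
\[
\int(\operatorname{div}\xi-\xi\cdot\nabla V)^2d\mu
=\int\Big(\sum_{i,l}\partial_i\xi_l\,\partial_l\xi_i+\langle H\xi,\xi\rangle\Big)d\mu .
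\]
Let $G:=\sqrt p\,B$ and $U:=G^m$, where $m\ge1$. Apply the formula to the columns of $\psi U$
and sum. Since $\sum_{i,j}U_{ij}\partial_iU_{lj}=(\dv(U^2)-U\dv U)_l$, the result is
\[
\|\psi\dv U\|^2=\int\psi^2\Big(\sum_{i,j,l}\partial_iU_{lj}\,\partial_lU_{ij}
+\Tr(HU^2)\Big)d\mu+2\int\psi\nabla\psi\cdot\big(\dv(U^2)-2U\dv U\big)d\mu .
\]
As $\|G\|_\op\le1$, we have $|\nabla U|\le m|\nabla G|$ and $\Tr(HU^2)\le\Tr(HG^2)$. So the
first integral is at most $m^2p\varepsilon$. Put $D_m:=\|\psi\dv(G^m)\|$ and
$D:=\sup_mD_m/m$. The supremum is finite, because
$|\dv(G^m)|\le m\sqrt n\,|\nabla G|+|\nabla V|$. We get
\[
D_m^2\le m^2p\varepsilon+2\|\nabla\psi\|(D_{2m}+2D_m)
\le m^2p\varepsilon+8m\|\nabla\psi\|D .
\]
Hence $D^2\le p\varepsilon+8\|\nabla\psi\|D$, and
$D_1\le D\le\sqrt{p\varepsilon}+8\|\nabla\psi\|$. Since
$4\|\nabla\psi\|^2=I(\psi^2)\le J_0$, this proves \eqref{div}.

Now put $J_1:=\max\{J_0,10^3\delta\varepsilon\}$ and suppose that $3J_1$ is not sufficient.
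We make two observations with Lemma \ref{obs}. The first is $\Phi=\sqrt{96\delta}\,B$. It is
allowed because $\psi|\nabla B|$ is bounded, and it adds at most
$96\delta\varepsilon\le J_1$ to the energy. The new label contains a symmetric matrix $B'$
with $|B'|=1$ such that, with probability at least $1-10\eta$,
\begin{equation}\label{ev1}
|B(X)-B'|^2<\tfrac14,\quad\text{and therefore}\quad\langle B(X),B'\rangle\ge\tfrac78 .
\end{equation}
The second is the linear map $\Phi(x)=\sqrt{J_1}\,B'x$, which adds $J_1$ to the energy. The
new label contains a vector $z$ such that, with probability at least $1-10\eta$,
\begin{equation}\label{ev2}
|B'X-z|<r:=\sqrt{24\delta/J_1}.
\end{equation}
Let $\rho$ and $S$ be the conditional density and the score of the final decomposition.
Then $\EE|S|^2\le3J_1$.

We contradict \eqref{ev2} by an integration by parts, as in the van Trees inequality
\cite{GL}. Let $\zeta(x)$ be the nearest point to $B'x-z$ in the closed ball of radius $r$
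about $0$. Then $|\zeta|\le r$ and $|\nabla\zeta|\le|B'|=1$, and $\nabla\zeta=B'$ wherever
$|B'x-z|<r$. For almost every label, the vector field $\rho e^{-V}B\zeta$ is locally
Lipschitz and integrable, with integrable divergence. Its divergence thus has integral
zero, and
\[
\EE\langle B,\nabla\zeta\rangle(X)=-\EE\big\langle\dv B(X)+B(X)S,\ \zeta(X)\big\rangle .
\]
By \eqref{ev1} and \eqref{ev2}, the left-hand side is at least
$\frac78(1-20\eta)-20\eta=\frac12$. By \eqref{div} and $\|B\|_\op\le p^{-1/2}$, the
right-hand side is at most
\[
r\Big(\sqrt\varepsilon+(4+\sqrt3)\sqrt{J_1/p}\Big)
\le\sqrt{24\delta\varepsilon/J_1}+6\sqrt{24\delta/p}<0.16+0.1 .
\]
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{contr}]
If $\beta T\ge n$, the set in \eqref{claim} is empty. We argue by downward induction, and
suppose that \eqref{claim} holds for $2T$ but fails for $T=q\ell$. Note that $n^q\le e^T$.

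\emph{Step 1: a distance function.} Put $p:=\beta T$. Let $\mathcal C$ be the convex set of
symmetric matrices of trace norm at most $p$. Let $A=A_t(x)$ be the difference between
$M=M_t(x)$ and its nearest point in $\mathcal C$, and let $a:=|A|$. If $\Tr M\le p$, then
$A=0$. Otherwise the nearest point is $(M-\tau)_+$, where $\tau>0$ is determined by
$\Tr(M-\tau)_+=p$, and $A=\min\{M,\tau\}$. In that case at least $p$ eigenvalues of $M$
exceed $\tau$, because $M\preceq\Id$. In both cases,
\begin{equation}\label{Aprop}
p\|A\|_\op^2\le a^2\le n,\qquad\Tr M\le p+\sqrt n\,a,\qquad AM=MA\succeq A^2 .
\end{equation}
The function $a^2=\operatorname{dist}(M,\mathcal C)^2$ is of class $C^1$ in $M$, with
gradient $2A$. Moreover the map $M\mapsto A$ is firmly nonexpansive, as it is for any
closed convex set. With $B:=A/a$, it follows that a.e.\ on $\{a>0\}$,
\begin{equation}\label{firm}
\langle A,\partial_iM\rangle=a\,\partial_ia,\qquad
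\sum_i\langle\partial_iA,\partial_iM\rangle\ge|\nabla A|^2=|\nabla a|^2+a^2|\nabla B|^2 .
\end{equation}

\emph{Step 2: dissipation.} Put $f:=a^q$ and $\Psi(t):=\int f^2w\,d\mu$. By \eqref{M},
\[
\Psi'=2q\int a^{2q-2}\,\langle A,LM-HM-MH\rangle\,w\,d\mu .
\]
By \eqref{Aprop}, $\langle A,HM+MH\rangle\ge2\Tr(HA^2)$. Integrating the term in $L$ by
parts and using \eqref{firm}, we get
\[
-\Psi'\ge2q\int\Big((2q-1)a^{2q-2}|\nabla a|^2+a^{2q}\,\cD(B)\Big)w\,d\mu
-2\int f|\nabla f||\nabla w|\,d\mu .
\]
Now $2q(2q-1)\ge2q^2$, and $2f|\nabla f||\nabla w|\le(|\nabla f|^2+9f^2)w$. Therefore
\begin{equation}\label{diss}
-\Psi'\ge\int|\nabla f|^2w\,d\mu+2q\int f^2\,\cD(B)\,w\,d\mu-9\Psi .
\end{equation}

\emph{Step 3: a time of slow decay.} By \eqref{Aprop} we have $\Psi(0)\le e^TW$, and
$f^2\ge e^{-T}$ wherever $\Tr M>p+1$. As \eqref{claim} fails for $T$, we get
$\Psi(T)>e^{-22T}W$. Since $\Psi'\le9\Psi$ by \eqref{diss}, it follows that
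$\Psi\ge e^{-31T}W$ on $[0,T]$. By the mean value theorem for $\log\Psi$, there is
$t\in(0,T)$ with $-\Psi'(t)\le23\Psi(t)$. Fix this $t$ and put $\psi:=f\sqrt{w/\Psi(t)}$.
Then $\|\psi\|=1$, and both $\psi$ and $\psi B$ are bounded and Lipschitz. From
\eqref{diss} and \eqref{Aprop},
\begin{equation}\label{psi}
I(\psi^2)\le8\cdot32+18=274,\qquad\int\cD(B)\,\psi^2d\mu\le\frac{16}q,\qquad
\psi^2\le e^{32T}\frac wW .
\end{equation}

\emph{Step 4: use of the previous scale.} By \eqref{claim} for $2T$ and the last bound in
\eqref{psi},
\[
\int\Tr M_{2T}\,\psi^2d\mu\le2\beta T+1+ne^{32T}e^{-42T}\le2\beta T+2 .
\]
Consider the heat decomposition of $\psi^2$ at time $4T$. By \eqref{bis} and Proposition
\ref{heat}, applied with $K=2e^{32T}$, it has energy at most $J_0:=2\beta$ and defect at
most $\delta:=100T$. We have $p=10^5\delta$ and $\|B\|_\op^2\le1/p$. So Lemma \ref{flat}
applies with $\varepsilon=16/q=16\ell/T$. It shows that
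$3\max\{2\beta,\,1.6\cdot10^6\ell\}\le6\beta\ell$ is sufficient, contrary to our
assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $6\beta\ell$ is not sufficient, so that \eqref{claim} holds for $T=\ell$. By
\eqref{bis}, the heat decomposition of $w/W$ at time $2\ell$ has energy at most
$9+(\beta\ell+2)/2\ell\le\beta$. By Proposition \ref{heat} with $K=k/W$, its ratio is at
least $\eta We^{-20\ell-16}$ with probability at least $1-2\eta$. Since $\beta$ is not
sufficient, this forces $W\le ke^{20\ell+16}$. The right-hand side of \eqref{claim} is thus
at most $ke^{16}/n$, for every large truncation level $R$. Letting $R\to\infty$ and using
$u\le\bar u$, we obtain
\[
\int\Tr M_\ell\;\frac uk\,d\mu\le\beta\ell+1+e^{16}.
\]
Hence the heat decomposition of $u/k$ at time $2\ell$ has energy at most
$4+(\beta\ell+1+e^{16})/2\ell\le\beta$, and its defect is at most $20\ell+16\le36\ell$. By
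Proposition \ref{spec}, the number $\beta+864\ell\le6\beta\ell$ is sufficient, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The case $k=1$ is trivial. Let $k\ge2$, and first let $\mu$ be regular and satisfy
\eqref{norm}. The decomposition of $u/k$ with a constant label has energy at most $4$ and
defect at most $\log(100k)$. By Proposition \ref{spec} and Theorem \ref{main}, the number
$C\log(1+\min\{k,n\})$ is sufficient. Proposition \ref{round} and scaling give
\[
\Lambda_{2k}\le C\log(1+\min\{k,n\})\,\lambda_k
\]
for every regular measure. Lemma \ref{approx} then gives the asserted bound on $\Lambda_k$
for every log-concave measure. The bound $\Lambda_k\le Ch_k^2$ is Lemma \ref{buser}, and
\eqref{easy} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{C}]
We compare the two quotients as Kuttler and Sigillito do in \cite{KS}. By the divergence
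theorem,
\[
\Big|\int_{\partial\Omega}f^2\,x\cdot\nu-n\int_\Omega f^2\Big|
=2\Big|\int_\Omega f\,x\cdot\nabla f\Big|\le2R\sqrt{\cR(f)}\int_\Omega f^2 .
\]
If $c$ is small enough, Theorem \ref{A} gives $\lambda_k\le\Lambda_k\le n^2/16R^2$. Taking
almost optimal disjoint functions for $\Lambda_k$, we get $\kappa_k\le2r'\Lambda_k/n$. Every
$k$-dimensional space of test functions contains a function with $\cR\ge\lambda_k$, and
$s\mapsto s/(n+2R\sqrt s)$ is increasing. Hence
\[
\sigma_k\ge\frac{r\lambda_k}{n+2R\sqrt{\lambda_k}}\ge\frac{2r\lambda_k}{3n}.
\]
The inequality $\sigma_k\le\kappa_k$ is the min-max principle. It remains to apply Theorem
\ref{A}.
\end{proof}

We end by showing that the logarithm in Theorem \ref{A} cannot be lowered. Since
$\lambda_k\le Ch_k^2$, only the case $\min\{k,n\}\ge4$ needs an argument.

\begin{example}\label{ex}
Let $m:=\lceil k/n\rceil$ and $\Omega:=(0,m)\times(0,1)^{n-1}$. Multiplying
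$\cos(\pi jx_1/m)$, for $0\le j<m$, by one of the functions
$1,\cos\pi x_2,\dots,\cos\pi x_n$ gives $mn\ge k$ orthogonal eigenfunctions. Thus
$\lambda_k\le2\pi^2$. Among any $k$ disjoint subsets of $\Omega$, one has volume at most
$m/k\le2/\min\{k,n\}\le1/2$. The unit cube is a $1$-Lipschitz image of Gaussian space, so a
subset of it of volume $v\le1/2$ has relative perimeter at least $cv\sqrt{\log(1/v)}$.
Apply this in each of the $m$ unit cubes that make up $\Omega$, and sum. We obtain
\[
h_k^2\ge c\log(1+\min\{k,n\})\,\lambda_k .
\]
\end{example}

\appendix
\section{General log-concave measures}\label{App}

Let $\mu$ be any measure in setting (\textsf{LC}). Let $X$ have law $\mu$, let $Z$ be an
independent standard Gaussian vector, and denote by $\mu_s$ the law of $Y:=X+sZ$, for
$s>0$. The conditional law of $X$ given $Y$ has a potential that exceeds $|x|^2/2s^2$ by a
convex function. In particular its centered moments are bounded uniformly in $Y$. The
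potential of $\mu_s$ is convex by Pr\'ekopa's theorem, and its derivatives of order at
least two are expressed by the cumulants of these conditional laws. Hence $\mu_s$ is
regular.

\begin{lem}\label{approx}
We have $\limsup_{s\to0}\lambda_k(\mu_s)\le\lambda_k(\mu)$ and
$\Lambda_k(\mu)\le4\liminf_{s\to0}\Lambda_{2k}(\mu_s)$.
\end{lem}

\begin{proof}
The first inequality holds because $\mu_s\to\mu$ in total variation, while test functions
and their gradients are bounded. For the second, let $\phi_1,\dots,\phi_{2k}\ge0$ be
disjoint, with norm $1$ and energy at most $\Lambda$ with respect to $\mu_s$. Put
$a_j(x):=\EE\phi_j(x+sZ)$. By Jensen's inequality and the Gaussian Poincar\'e inequality,
\[
\cE(a_j)\le\Lambda,\qquad\EE|a_j(X)-\phi_j(X+sZ)|^2\le s^2\Lambda .
\]
Since $\hat\phi_j=\phi_j$, the disjoint functions $\hat a_j$ satisfy
$\|\hat a_j\|\ge1-2ks\sqrt\Lambda$. By \eqref{hat}, at least $k$ of them have energy at most
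$4\Lambda$. Let $s\to0$.
\end{proof}

\begin{lem}\label{buser}
We have $\Lambda_k\le Ch_k^2$ for every $k$.
\end{lem}

\begin{proof}
We follow Ledoux \cite{Le}, with a Markov operator that requires no smoothness. Let $X'$ be
a conditionally independent copy of $X$ given $Y$, and put
$\mathcal Tf(x):=\EE[f(X')\mid X=x]$. This is the Gaussian convolution of a function
bounded by $\|f\|_\infty$, so $|\nabla\mathcal Tf|\le\|f\|_\infty/s$. The conditional laws
satisfy the Gaussian isoperimetric inequality at scale $s$ \cite{BL}. Hence, for bounded
Lipschitz $f$,
\[
\int|\mathcal Tf-f|\,d\mu\le\EE|f(X)-f(X')|\le Cs\int|\nabla f|\,d\mu .
\]
Approximating indicator functions, we get
$\int|\mathcal T\mathbf 1_A-\mathbf 1_A|\,d\mu\le Cs\,\mu^+(A)$.

Let $A_1,\dots,A_k$ be disjoint with $\mu^+(A_j)\le h\,\mu(A_j)$, and choose $s=1/(8Ch)$.
Then $\mathcal T\mathbf 1_{A_j}\ge3/4$ on at least half of $A_j$. The functions
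$\phi_j:=(\mathcal T\mathbf 1_{A_j}-\frac12)_+$ are disjoint, because
$\sum_j\mathcal T\mathbf 1_{A_j}\le1$. Moreover $\|\phi_j\|^2\ge\mu(A_j)/32$ and
$\mu[\phi_j>0]\le2\mu(A_j)$. Thus $\cR(\phi_j)\le64/s^2$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ABS} S. Arora, B. Barak and D. Steurer, Subexponential algorithms for unique games
and related problems, \emph{J. ACM} 62 (2015).
\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov
diffusion operators}, Springer, 2014.
\bibitem{BL} D. Bakry and M. Ledoux, L\'evy--Gromov's isoperimetric inequality for an
infinite dimensional diffusion generator, \emph{Invent. Math.} 123 (1996).
\bibitem{BKL} P. Bizeul, B. Klartag and J. Lehec, Presenting a proof of the
Kannan--Lov\'asz--Simonovits conjecture, arXiv:2610.05474.
\bibitem{Bu} P. Buser, A note on the isoperimetric constant, \emph{Ann. Sci. \'Ecole Norm.
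Sup.} 15 (1982).
\bibitem{Ch} J. Cheeger, A lower bound for the smallest eigenvalue of the Laplacian, in
\emph{Problems in analysis}, Princeton Univ. Press, 1970.
\bibitem{Cheng} S.-Y. Cheng, Eigenvalue comparison theorems and its geometric applications,
\emph{Math. Z.} 143 (1975).
\bibitem{El} R. Eldan, Thin shell implies spectral gap up to polylog via a stochastic
localization scheme, \emph{Geom. Funct. Anal.} 23 (2013).
\bibitem{EL} K. D. Elworthy and X.-M. Li, Formulae for the derivatives of heat semigroups,
\emph{J. Funct. Anal.} 125 (1994).
\bibitem{Fu} K. Funano, Eigenvalues of Laplacian and multi-way isoperimetric constants on
weighted Riemannian manifolds, arXiv:1307.3919.
\bibitem{GL} R. D. Gill and B. Y. Levit, Applications of the van Trees inequality: a
Bayesian Cram\'er--Rao bound, \emph{Bernoulli} 1 (1995).
\bibitem{GSV} D. Guo, S. Shamai and S. Verd\'u, Mutual information and minimum mean-square
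error in Gaussian channels, \emph{IEEE Trans. Inform. Theory} 51 (2005).
\bibitem{HM} A. Hassannezhad and L. Miclo, Higher order Cheeger inequalities for Steklov
eigenvalues, arXiv:1705.08643.
\bibitem{Kl} B. Klartag, Needle decompositions in Riemannian geometry, \emph{Mem. Amer.
Math. Soc.} 249 (2017); arXiv:1408.6322.
\bibitem{KS} J. R. Kuttler and V. G. Sigillito, Inequalities for membrane and Stekloff
eigenvalues, \emph{J. Math. Anal. Appl.} 23 (1968).
\bibitem{Le} M. Ledoux, Spectral gap, logarithmic Sobolev constant, and geometric bounds,
\emph{Surv. Differ. Geom.} IX (2004).
\bibitem{LOT} J. R. Lee, S. Oveis Gharan and L. Trevisan, Multiway spectral partitioning and
higher-order Cheeger inequalities, \emph{J. ACM} 61 (2014).
\bibitem{Li} Y. Li, A sharp higher-order Cheeger inequality, arXiv:2609.35369.
\bibitem{Liu} S. Liu, An optimal dimension-free upper bound for eigenvalue ratios,
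arXiv:1405.2213.
\bibitem{LRTV} A. Louis, P. Raghavendra, P. Tetali and S. Vempala, Many sparse cuts via
higher eigenvalues, \emph{Proc. STOC} (2012).
\bibitem{Mi1} L. Miclo, On eigenfunctions of Markov processes on trees, \emph{Probab. Theory
Related Fields} 142 (2008).
\bibitem{Mi2} L. Miclo, On hyperboundedness and spectrum of Markov operators, \emph{Invent.
Math.} 200 (2015).
\bibitem{Mil} E. Milman, On the role of convexity in isoperimetry, spectral gap and
concentration, \emph{Invent. Math.} 177 (2009).
\bibitem{PW} L. E. Payne and H. F. Weinberger, An optimal Poincar\'e inequality for convex
domains, \emph{Arch. Rational Mech. Anal.} 5 (1960).
\bibitem{vRS} M.-K. von Renesse and K.-T. Sturm, Transport inequalities, gradient estimates,
entropy and Ricci curvature, \emph{Comm. Pure Appl. Math.} 58 (2005).
\bibitem{W} F.-Y. Wang, Logarithmic Sobolev inequalities on noncompact Riemannian manifolds,
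\emph{Probab. Theory Related Fields} 109 (1997).
\end{thebibliography}

\end{document}
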